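# Graphs with No Odd $K_t$ Minor are $(2+o(1))t$-Colourable

Claude

*Autonomous unpublished manuscript*

*Abstract.* Reed and Seymour [1998] proposed a way to colour $K_{t+1}$-minor-free graphs with $2t$ colours, and Scott, Seymour and Wood showed that it cannot work. We prove that the bound nevertheless holds asymptotically, even when only odd minors are excluded. The best previous coefficient for odd minors was 60, and no coefficient below $3/2$ is possible.

## 1 Introduction

Hadwiger conjectured that graphs with no $K_t$ minor are $(t-1)$-colourable. Gerards and Seymour conjectured the same for graphs with no odd $K_t$ minor. Both conjectures are false: $(\frac32-o(1))t$ colours may be needed, by Kühn, Sauermann, Steiner and Wigderson [12] for odd minors, and by OpenAI [18] and Ryan (see [20]) for minors. What remains is to find the right coefficient. Norin and Steiner [17] proved that $O(t)$ colours suffice for minors, and Postle and Wood [20] obtained $30t$. By a theorem of Steiner [25], this gives $60t$ for odd minors.

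A *model* of $H$ in $G$ consists of disjoint trees, one for each vertex of $H$, and a connecting edge for each edge of $H$. Colour each tree properly with $+$ and $-$. The model is *odd* if this can be done with every connecting edge monochromatic, and then $H$ is an *odd minor* of $G$. This relation is transitive. The model is *bipartite* if every connecting edge can be made bichromatic.

For fractional colouring, the coefficient 2 was obtained by Reed and Seymour [22], and for odd minors by Kawarabayashi and Reed [9]. Reed and Seymour asked whether every graph has a chordal partition into bipartite parts, which would give the same bound for ordinary colouring. Scott, Seymour and Wood [24] refuted this, and showed that chordal partitions alone give nothing better than $O(t^{4/3})$. We reach the coefficient 2 by other means.

**Theorem 1.** *For every $\varepsilon>0$ and all sufficiently large $t$, every graph with no odd $K_t$ minor is $(2+\varepsilon)t$-colourable.*

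We do not know whether 2 is optimal. As in [4, 17], the proof treats small graphs first.

**Lemma 2.** *Every $n$-vertex graph with no odd $K_t$ minor has chromatic number at most $2t+O(n^{0.95})$.*

The main work is to pass to large graphs while losing only $o(t)$ colours. Earlier reductions, beginning with that of Delcourt and Postle [4], lose a constant factor. We show that a minimal counterexample has a region with many separators of order $O(t)$. These form either a star (Section 5) or a long tube (Section 7), and both configurations are reducible. The dichotomy is in the spirit of Geelen and Joeris [6]. Other borrowed ideas are credited where they appear.

## 2 Tools

Throughout, $t$ is large, and we omit inessential roundings. Let $L=\exp((\log t)^{2/3})$, so $L^a=t^{o(1)}$ for fixed $a$. A vertex set is *small* if it has at most $t^{1.01}$ elements, and a graph is *small* if it has at most $t^{1.02}$ vertices. We write $N(Y)$ for the set of neighbours of $Y$ outside $Y$. "Whp" means with probability $1-o(1)$.

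Besides the theorems of Menger, König and Rado, and McDiarmid's bounded differences inequality, we use the following.

**(T1)** [11, 27] Average degree $Cr\sqrt{\log r}$ forces a $K_r$ minor.

**(T2)** [14, 26] Average degree $4r$ forces an $r$-connected subgraph. Every $10r$-connected graph is $r$-linked.

**(T3)** [16] Let $G$ have no $K_r$ minor. For every set $Z$, only $O(|Z|\log r)$ vertices outside $Z$ have at least $2r$ neighbours in $Z$. If $G$ is $Cr(\log r)^{0.3}$-connected, it has at most $r(\log r)^{7/4}$ vertices.

**(T4)** [1] A vertex-weighted $n$-vertex graph with no $K_r$ minor has a set of at most $r^{3/2}\sqrt n$ vertices whose deletion leaves no component with more than half the weight.

**(T5)** ([7]; see [8] for this form) If $\chi_f(G)\ge 7r$, then $G$ has an $r$-connected subgraph $J$ with $\chi_f(J)\ge\chi_f(G)-6r$.

**(T6)** [5] For $S\subseteq V(G)$, either there are $r$ disjoint odd paths with both ends in $S$, or $2r-2$ vertices meet all such paths.

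**(T7)** [5] Let $G$ have a bipartite $K_{12t}$ model and no odd $K_t$ minor. Then for some $Z$ with $|Z|\le 8t$, the block of $G-Z$ that meets all the trees avoiding $Z$ is bipartite.

**(T8)** [23] Let $|S|=s$, and let $G$ have a $K_{2s}$ model. Suppose that no separation $(A,B)$ of order less than $s$ has $S\subseteq A$ and a tree of the model inside $B-A$. Then the parts of any partition of $S$ lie in disjoint trees.

**(T9)** [13] Suppose that in an $m$-vertex multigraph, at least $dj$ edges leave every set of $j\le m/2$ vertices. Then, with unit capacities, $\Omega(d/(m\log m))$ units of flow can be sent between all pairs simultaneously.

An odd $K_{2r}$ model contains a bipartite $K_r$ model: swap the colours on $r$ trees and join each of them to a different one of the rest. Also, if a graph has no bipartite $K_r$ model, then all its minors have average degree $O(r\sqrt{\log r})$. To see this, swap colours on trees at random and apply (T1) to the bichromatic edges.

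Suppose we have disjoint trees $T_i$ and stable sets $C_i\subseteq V(T_i)$, the vertices of $C_i$ being at even distances in $T_i$. To *fold* is to delete each $V(T_i)-C_i$ and identify each $C_i$ to one vertex. The result is an odd minor.

## 3 Small Graphs: Proof of Lemma 2

The following parity lemma is from [22].

**Lemma 3.** *Let $N_1,\dots,N_s$ be non-empty vertex sets in a connected graph. There is a non-empty connected induced bipartite subgraph $H$ that either meets every $N_i$, or is a path of odd length meeting some $N_i$ only in its first vertex and some $N_j$ only in its last.*

*Proof.* Take a minimal connected induced subgraph meeting every $N_i$. Each of its non-cut vertices is its only vertex in some $N_i$. Suppose that one of its blocks contains an odd cycle. From each vertex of the cycle, take a shortest path to a non-cut vertex using no edge of the block. Two consecutive paths have the same parity. Together with the edge between them, they form the required path. ∎

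We run the Reed–Seymour construction at random, and show that the set it colours is close to a uniformly random set. Let $\lambda=n^{-1/9}$ and $M=2\lceil2\lambda^{-1}\log n\rceil$.

**The process.** We grow disjoint trees of processed vertices. In each tree $B$, one side of the bipartition is *kept* and is stable in $G$. Let $N_B$ be the set of neighbours of the kept vertices of $B$.

The unprocessed vertices are partitioned into *cells*. Each cell has a *list* of trees, any two of which are joined by an edge between kept vertices. So a list has fewer than $t$ members. Some edges are *marked*, including all edges between cells, and all edges from a cell to kept vertices of trees not on its list. Initially there is one cell, with an empty list.

Before each move, apply the following rules for as long as possible, marking edges as required. The parts of a split cell inherit its list.

- Split a cell into $A$ and $A'$ if fewer than $\lambda|A||A'|$ edges join them.
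- Split a cell with fewer than $\lambda n$ vertices into singletons.
- Remove $B$ from the list of a cell $C$ if $|N_B\cap C|<\lambda|C|$.

Each rule marks at most $\lambda n^2/2$ edges over the whole process.

To make a move, take a cell $C$. Choose $v_1$ uniformly in $C$, and then $v_2,\dots,v_M$, each uniformly among the vertices of $C$ dominated by the earlier ones. Each step multiplies the expected number of undominated vertices by at most $1-\lambda$. So with probability at least $1/2$, the first $M/2$ vertices dominate $C$ and the rest meet $N_B$ for every $B$ on the list. Condition on this event.

Apply Lemma 3 in $G[\{v_1,\dots,v_M\}]$ to get $H$. Toss a fair coin to name its sides $I$ and $J$. Process $H$ and keep $I$, as follows.

- If $\emptyset\ne N_B\cap V(H)\subseteq J$ for some $B$ on the list, add a spanning tree of $H$ to $B$.
- Otherwise $I$ meets every $N_B$, and a spanning tree of $H$ joins the list. (If $I=\emptyset$, just discard $H$.)

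If $|C|>1$, each $v_i$ was drawn from at least $\lambda^2n$ vertices. Hence any $j\ge2$ given vertices lie in $H$ with probability at most
$$2\,(M/\lambda^2n)^j.\tag{1}$$

**The kept set $X$ is easy to colour.** Use $t+g$ colours, where $g=n\sqrt\lambda$. Give each new tree a random colour not used on the list it joins, and give this colour to its kept vertices. Unmarked edges are properly coloured, and each marked edge is monochromatic with probability at most $1/g$. So every possible outcome $X$ satisfies $\chi(G[X])\le t+O(n^{17/18})$.

**There are many outcomes.** Let $\mu_s$ be the distribution of the $s$-th move $\sigma=(I,J)$, given the past. Say $\sigma$ *agrees* with a set $X$ if $I\subseteq X$ and $J\cap X=\emptyset$. Put
$$Z_s(X)=\sum_{\sigma\text{ agreeing with }X}\mu_s(\sigma)\,2^{|I|+|J|},$$
with $Z_s=1$ once the process has ended.

For fixed $X$, consider the process that picks each agreeing move with probability $\mu_s(\sigma)2^{|I|+|J|}/Z_s(X)$. A run with outcome $X$ and original probability $\pi$ now has probability $\pi2^n/\prod_sZ_s(X)$. These probabilities sum to at most 1. So by Jensen's inequality, the proportion of subsets of $V(G)$ that are outcomes is at least
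$$\mathbb E\prod_sZ_s(X)^{-1}\ \ge\ \exp\Big(-\sum_{s\le n}\log\mathbb E\,Z_s(X)\Big),$$
where $X$ is now the random outcome.

Fix the past and a possible move $\sigma$. Follow the quantity that equals $2^i$ when $i$ vertices of $\sigma$ have been processed, all in agreement with $\sigma$, and equals 0 after a disagreement. Its final value is the factor multiplying $\mu_s(\sigma)$ in $Z_s(X)$. A move meeting $\sigma$ in at most one vertex preserves its expectation. A move meeting $\sigma$ in $j$ vertices multiplies it by at most $2^j$. By (1), each move multiplies its expectation by $1+O(M^4/\lambda^4n^2)$. Thus $\log\mathbb E Z_s=O(M^4/\lambda^4n)$, and the proportion of outcomes is at least $\exp(-O(n^{8/9}\log^4n))$.

By McDiarmid's inequality, a uniformly random set $W$ therefore has $\mathbb E\chi(G[W])\le t+O(n^{17/18}\log^2n)$. Since $\chi(G)\le\chi(G[W])+\chi(G-W)$, Lemma 2 follows. ∎

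## 4 Random Subgraphs and Bipartite Models

A *pair* $(F,Y)$ is a small graph $F$ with a set $Y$ such that $V(F)-Y$ is stable. It is *$\kappa$-connected* if every vertex of $Y$ has degree at least $\kappa$, and no two vertices of $Y$ are separated by fewer than $\kappa$ other vertices. It is *$\kappa$-rich* if $F$ stays non-bipartite after deleting fewer than $\kappa$ vertices.

For a constant $p>0$, a random set $R$ is *$p$-random* if both of the following hold:

- $R$ is determined by at most $t^{1.1}$ independent trials, and changing one trial changes $O(t^{0.1})$ elements of $R$;
- any three or fewer given vertices lie in $R$ with probability at least $p$.

The next two lemmas adapt ideas from [3] and the cut tests of [19, 8].

**Lemma 4.** *Let $(F,Y)$ be a pair and let $R$ be $p$-random. Whp the following holds for all disjoint sets $A,B$ with no edge between them, and all $a\in A$, $b\in B$. There is a set $U$ with $|U|\le4|R-(A\cup B)|/p+t^{0.99}$ such that $U$, together with the vertices of $Y$ having at most $t^{0.99}$ neighbours outside $U$, meets every path from $(A\cap Y)\cup N(a)$ to $(B\cap Y)\cup N(b)$.*

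*Proof.* Let $u=|R-(A\cup B)|$. For a set $T$, write $T^*$ for the set of all vertices with a neighbour in $T$.

Greedily choose $T_A\subseteq A$, containing $a$ and of size at most $t^{0.13}$, such that $T_A^*$ contains every vertex with at least $t^{0.9}$ neighbours in $A$. Choose $T_B$ similarly, and let $W=V(F)-T_A^*-T_B^*$. Greedily choose $T_W\subseteq W$ of size $O(t^{0.07})$ such that each vertex of $W$ has at most $t^{0.95}$ neighbours outside $T_W^*$. Then $|T_W^*\cap R|\le u+O(t^{0.97})$.

For each possible $(T_A,T_B)$, fix in advance a maximal family $\mathcal P$ of disjoint $T_A^*$–$T_B^*$ paths with at most three vertices. None lies inside $A\cup B$, so at most $u$ lie inside $R$.

There are at most $\exp(t^{0.14})$ triples $(T_A,T_B,T_W)$. By McDiarmid's inequality, whp all of them satisfy $|T_W^*\cap R|\ge p|T_W^*|-t^{0.9}$, and have at least $p|\mathcal P|-t^{0.9}$ paths of $\mathcal P$ inside $R$. So $U=T_W^*\cup V(\mathcal P)$ has the required size.

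A path as in the statement that avoids $W\cap Y$ runs from $T_A^*$ to $T_B^*$. It has such a subpath with interior in the stable set $W-Y$. This subpath has at most three vertices, so it meets $V(\mathcal P)$. ∎

**Lemma 5.** *Let $(F,Y)$ be $\kappa$-connected with $\kappa\ge t/\log^4t$, and let $R$ be $p$-random. Whp every vertex of $Y$ has $p\kappa/2$ neighbours in $R$, and $(F[R'],Y\cap R')$ is $(p\kappa/10)$-connected for every $R'\supseteq R$. If $(F,Y)$ is also $\kappa$-rich, whp all these pairs are $(p\kappa/20)$-rich.*

*Proof.* The degree bound is McDiarmid's inequality. If fewer than $p\kappa/10$ vertices separate $a,b\in Y$ in $F[R']$, then Lemma 4 gives fewer than $\kappa/2$ vertices separating them in $F$, which is impossible.

Suppose $(F,Y)$ is also $\kappa$-rich. After deleting fewer than $\kappa$ vertices of $F$, the rest of $Y$ lies in one non-bipartite component. It follows that the bipartite double cover of $(F,Y)$ is $\kappa$-connected. The argument above applies to the cover, which is only twice as large. So after deleting fewer than $p\kappa/20$ vertices from $F[R']$, the two lifts of a remaining vertex of $Y$ are still joined by a path. This gives an odd closed walk. ∎

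**Lemma 6.** *For each $\gamma>0$ there is $\gamma'>0$ as follows. Let $(F,Y)$ be $\gamma t$-connected, with $|Y|\ge\gamma t$ and $|V(F)-Y|\le t/\gamma$. Let $R_0,R_1,R_2$ be disjoint $\gamma$-random sets. Whp, for every $T\subseteq Y$ with $|T|\le\gamma't$, any disjoint pairs in $T$ can be joined by disjoint paths with interiors in $(R_0\cup R_1\cup R_2)-T$. If $(F,Y)$ is $\gamma t$-rich, the parities of the paths can be prescribed.*

*Proof.* Whp $F[R_0]$ has average degree $\Omega(t)$. So $F[R_0]-T$ has a bipartite $100\gamma't$-connected subgraph $H$. By Lemma 5 and Menger's theorem, $T$ is joined to $H$ by $|T|$ disjoint paths in $F[R_1\cup T\cup V(H)]$. Linking their ends in $H$ proves the first claim.

In the rich case, obtain $F'$ from $F[R_2\cup V(H)]$ by deleting $T$ and these ends. Let $S$ be one side of $H$. After deleting any $2|T|$ further vertices, Lemma 5 gives an odd cycle in $F'$ with two disjoint paths to $S$, and hence an odd path with both ends in $S$. By (T6), $F'$ has $|T|$ disjoint such paths. Each has a subpath meeting $H$ exactly in its ends, whose parity disagrees with the bipartition of $H$. Route each pair of the wrong parity through one of these subpaths, using (T2). ∎

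**Lemma 7.** *Let $J[R]$ be $200g^2x$-connected, and let every vertex of $J$ have $200g^2x$ neighbours in $R$. If $J-R$ contains $\binom g2$ disjoint bipartite $K_{4x}$ models, then $J$ has a bipartite $K_{gx}$ model.*

*Proof.* There are at most $s=2g^2x$ trees in all, and $J[R]$ has a bipartite $12s$-connected subgraph $H$. Join the trees to $H$ by disjoint paths through $R$. After possibly swapping the colours of a model, $2x$ of its paths agree with the bipartition of $H$. Retain only these paths and their trees.

Take $g$ groups of $x$ labels. Assign one model to each pair of groups, and give its retained trees the labels of those two groups. By (T2), disjoint trees in $H$ join the paths with equal labels. ∎

We now give two sources of bipartite models of linear order.

**Lemma 8.** *There is $c>0$ as follows. Let $t/\log t\le r\le t$. Suppose a small graph on $n\ge1$ vertices has an ordering in which all but $n/L$ vertices have at least $r$ earlier neighbours. Then it has a bipartite $K_{cr}$ model.*

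*Proof.* A greedy bipartition retains half the earlier neighbours of every vertex. So we may assume the graph is bipartite. For a large constant $C$, put
$$\rho_0=C(\log t)^{0.3},\quad \rho_{i+1}=C\sqrt{\rho_i},\quad K_0=\log^2t,\quad K_{i+1}=(K_i\log^3t)^{\rho_i+1}.$$
We prove by induction on $i$ that, for $10^it/\log^2t\le r\le t$, the hypothesis with $K_i$ in place of $L$ gives a $K_{r/\rho_i}$ minor. This suffices, since for $i=\lceil\log_2\log\rho_0\rceil$ we have $\rho_i\le eC^2$ and $\log K_i\le(\log t)^{0.6+o(1)}$.

First we pass to a highly connected subgraph, by Mader's argument. Let $K$ be the current $K_i$. Keep at most $r$ edges from each vertex to earlier vertices, and put $d(X)=r|X|-e(X)$. Then $d(X)\ge r^2/4$ whenever $|X|\ge r/2$.

Choose $X$ minimal with $|X|\ge r/2$ and $d(X)\le r^2/8+r|X|/K$. Then $|X|\ge Kr/8$ and $d(X)\le2r|X|/K$. By minimality, $X$ induces minimum degree greater than $r/2$. It is also $(r/8)$-connected, since otherwise one side of a separation would contradict minimality. All but $4|X|/K$ of its vertices have $r/2$ earlier neighbours in $X$.

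The case $i=0$ now follows from (T3). For the step from $i$ to $i+1$, assume there is no $K_{r/20}$ minor. Split $X$ into random halves $V_0$ and $R$. By Lemma 5, $R$ induces an $\Omega(r)$-connected graph and every vertex has $\Omega(r)$ neighbours in $R$. All but $4|X|/K_{i+1}$ vertices have $r/5$ earlier neighbours in $V_0$.

Let $x=r/40\rho_i$ and $g=c_1\sqrt{\rho_i}$, for a small absolute constant $c_1$. Take consecutive intervals $I_1,\dots,I_{\binom g2}$ from the start of $V_0$, with
$$|I_j|=K_i\log^2t\,\big(|I_1|+\dots+|I_{j-1}|+4|X|/K_{i+1}\big).$$
By (T3), all but $|I_j|/K_i$ vertices of $I_j$ have $r/10$ earlier neighbours in $I_j$. By induction each $I_j$ contains a $K_{4x}$ minor. Lemma 7 completes the step. ∎

The next proof is the thinning argument of Liu and Luo [15], OpenAI [19] and Gu and Xu [8], with Lemma 7 handling parity.

**Lemma 9.** *There is $C$ such that, for $t/\log t\le q\le t$, every small graph with no bipartite $K_q$ model is $Cq$-choosable.*

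*Proof.* By Lemma 2, the graph has $\chi_f\le5q$. We colour in stages. At stage $j\ge0$, the uncoloured graph $F$ has $\chi_f(F)\le r=5q/2^j$. The last stage is the first with $r\le q/\log^2t$.

Stage $j$ has $N=\beta(j+1)r$ bins, for a large constant $\beta$, except that the last stage has $N=q$ bins. There are $O(q)$ bins in total. Put the colours into bins at random. If $C$ is large, then whp every list meets at least half the bins of every stage.

By cutting up large stable sets, $F$ has a fractional colouring of weight $2r$ using sets of size at most $t^{0.1}$. For each bin, independently sample a set from it, and colour those vertices of the set whose lists meet the bin. Each vertex lies in the uncoloured set $R$ with probability at most $\rho=e^{-N/4r}$. At the last stage, whp $R=\emptyset$. At any other stage we need an outcome with $\chi_f(F[R])\le r/2$. Suppose there is none.

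Let $g=2^{j+5}$, $m=\binom g2$ and $\kappa=C'g^2r$, for a large absolute constant $C'$. Choose $\beta$ so that $\kappa\rho\le r/200$ and $m\rho\le1/10$. Repeatedly split $F$ along separations of order less than $\kappa$, keeping the separator on both sides, until each part is $\kappa$-connected or has at most $2\kappa$ vertices. Each split reduces $\sum\max(|\text{part}|-\kappa,0)$, so there are at most $|V(F)|$ splits.

Whp $R$ has fewer than $r/32$ vertices in each separator and in each part of size at most $2\kappa$. Whp also $\chi_f(J[R])$ is within $t^{0.9}$ of its mean for every part $J$. By (T5), $F[R]$ has an $(r/32)$-connected subgraph with $\chi_f\ge r/4$, and this lies in a $\kappa$-connected part $J$. Hence $\mathbb E\chi_f(J[R])\ge0.24r$.

Take independent copies $R_1,\dots,R_m$ of $R\cap V(J)$, and let $S_i$ be the set of vertices lying only in $R_i$. Using dual weights for $\chi_f$, we get $\mathbb E\chi_f(J[S_i])\ge(1-m\rho)\,0.24r$. So whp every $\chi_f(J[S_i])\ge r/5$. By Lemma 2, each $J[S_i]$ then has a bipartite $K_{r/25}$ model. The set $V(J)-\bigcup R_i$ is $\frac12$-random. Lemmas 5 and 7, with $x=r/100$, give a bipartite $K_q$ model, a contradiction. ∎

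## 5 A Minimal Counterexample

Fix $0<\varepsilon\le1/100$. Let $k_0=(2+\varepsilon)t$ and $k=k_0+20\varepsilon t$. It suffices to prove Theorem 1 with $k$ colours. Let $G$ be a counterexample with fewest vertices. Every odd minor of $G$ with fewer vertices is $k$-colourable. By Lemma 2, every small odd minor of $G$ is $k_0$-colourable.

A vertex *sees* the colours of its neighbours. Let $\operatorname{Sat}(Z)$ be the set of vertices outside $Z$ with at most $t$ neighbours outside $Z$.

**Lemma 10.** *Let $Y,Z$ be disjoint sets and let $r\ge1$. One of the following holds.*

*(a) $Y$ has an ordering in which all but $2|Z|$ vertices have at least $r$ earlier neighbours.*

*(b) There are a non-empty $X\subseteq Y$ and a $k$-colouring of $G-X$ such that each $x\in X$ has fewer than $r$ neighbours in $Y-X$ and sees fewer than $t$ colours on $Z$.*

*In particular, $|\operatorname{Sat}(Z)|\le2|Z|$.*

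*Proof.* Start with $X=Y$ and the partition of $Z$ into singletons. While some $x\in X$ has neighbours in two classes with no edge between them, merge those classes and remove $x$ from $X$. At most $|Z|$ vertices are removed. The classes adjacent to any remaining vertex now form an odd clique model, so there are fewer than $t$ of them.

Let $E(x)$ be the set of pairs of neighbours of $x$ that lie in a common class. Let $\operatorname{rk}(X)$ be the rank of $\bigcup_{x\in X}E(x)$ in the graphic matroid on $Z$. Apply the following steps for as long as possible.

- Remove from $X$ a vertex with at least $r$ neighbours in $Y-X$.
- Remove a set $X_1$ with $\operatorname{rk}(X)-\operatorname{rk}(X-X_1)>|X_1|$.

The second step removes at most $|Z|$ vertices in total. If $X$ becomes empty, then (a) holds.

Otherwise, by Rado's theorem, there is a basis of $\bigcup_{x\in X}E(x)$ using at most one pair from each $E(x)$. Join each such pair through its vertex $x$, fold, and delete the rest of $X$. Colouring the result gives (b).

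Finally, take $Y=\operatorname{Sat}(Z)$ and $r=t+1$. The colouring in (b) would extend greedily, so (a) holds and $|Y|\le2|Z|$. ∎

Call a non-empty small set $P$ *$Z$-pendant* if it is disjoint from $Z\cup\operatorname{Sat}(Z)$ and $|N(P)-Z|\le\varepsilon t$.

**Lemma 11.** *Fix $C\ge3$. If $|Z|\le Ct$, then there are fewer than $L$ disjoint $Z$-pendant sets.*

*Proof.* Suppose there are $L$ of them.

**Cleaning.** Replace each such set $P_0$ by a minimal non-empty $P\subseteq P_0$ with $|N(P)\cap P_0|\le2\varepsilon t$. Then $|N(P)-Z|\le3\varepsilon t$, so $|P|\ge t/2$. Let $F$ be formed by the edges of $G[P_0]$ with an end in $P$. The pair $(F,P)$ is $\varepsilon t$-connected, since one side of a smaller cut would contradict minimality.

If this pair is not $\varepsilon t$-rich, then deleting fewer than $\varepsilon t$ vertices from $P$ leaves a bipartite set. Apply Lemma 10 to the union of all such sets, with $r=5\varepsilon t$. In case (b) the colouring extends, one set at a time: each vertex has $t/2$ free colours, and small bipartite graphs are $O(\log t)$-choosable. In case (a) the first $\varepsilon t$ vertices of each set are exceptional, so there are at most $2C/\varepsilon$ sets. Discard them. Call the remaining sets $P$ *pieces*.

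Let $r=t/\log t$. Call $z\in Z$ *dense* for $P$ if it has at least $r$ neighbours in $P$. Some $y\in P$ has only $o(t)$ non-dense neighbours in $Z$. Take a maximum matching between $P-y$ and the non-dense vertices of $Z$, and a minimum vertex cover of the edges between these sets. Let $S_P$ consist of the dense vertices and the matched vertices of $Z$. Let $X_P\ni y$ be $P$ minus the cover. Then:

(i) all but $4\varepsilon t$ vertices of $N(X_P)$ lie in $S_P$ or are matched to it, and they correspond to distinct vertices of $S_P$;

(ii) any $r$ vertices of $S_P$ have distinct neighbours in $P$.

**What a piece can do.** Split $V(F)$ into four random parts. By (T1), one contains a $K_{3r}$ model. By Lemma 6, we may join any $r$ vertices of $P$ to distinct trees of this model through the other three parts, with prescribed parities.

Choose $r$ vertices of $S_P$ at random (all of them if there are fewer), and choose random parities. By (ii), we obtain pairwise adjacent trees rooted at the chosen vertices. Colour all roots $+$. Each pair in $S_P$ then gets a monochromatic edge between its trees with probability $\Omega(\log^{-2}t)$, and likewise a bichromatic edge.

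**Making the sets $S_P$ nearly independent.** This step is a form of correlation rounding [21]. Let $\gamma=\varepsilon/C$ and $\eta=\gamma^3/8$, and let $\zeta>0$ be sufficiently small in terms of these.

For a non-empty family $\mathcal D$ of pieces with uniform measure $\mu$, put $E_z=\{P\in\mathcal D:z\in S_P\}$ and $p_z=\mu(E_z)$. Choose $\mathcal D$ to maximise $\sum_zp_z^2+\zeta t\log|\mathcal D|$. Then $|\mathcal D|=\Omega(L)$. For any $E\subseteq\mathcal D$, compare $\mathcal D$ with $E$ and $\mathcal D-E$, and average the two inequalities with weights $\mu(E)$ and $1-\mu(E)$. This gives
$$\sum_z\big(\mu(E\cap E_z)-\mu(E)p_z\big)^2\le\zeta t.\tag{2}$$

Let $Z_0=\{z:p_z<\gamma\}$. For $1\le j\le2/\gamma$, let $Z_j$ be the set of $z\notin Z_0$ with $\lfloor(1+\gamma)/p_z\rfloor=j$. By (2) and Cauchy–Schwarz, $|S_P\cap Z_j|$ exceeds its mean by $\gamma^2t$ with probability at most $\sqrt{C\zeta}/\gamma^2$. Fix $P\in\mathcal D$ for which this happens for no $j\ge0$. By deleting at most $3\varepsilon t$ vertices from $S_P$, we get a set $S$ disjoint from $Z_0$ with $j|S\cap Z_j|\le\max(|Z_j|-\gamma^2t,0)$ for all $j\ge1$.

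Extend the vertices of $S\cap Z_j$ greedily to disjoint $j$-subsets $Q$ of $Z_j$. By (2), each added vertex $z$ can be chosen with $|\mu(E\cap E_z)-\mu(E)p_z|\le\eta$, where $E$ is the union of $E_{z'}$ over the current members $z'$ of $Q$.

Call a pair $zz'$ *popular* if $\mu(E_z\cap E_{z'})\ge\eta$. Each $Q$ is connected by popular pairs. Also, the union of $E_z$ over $z\in Q$ has measure at least
$$1-\Big(1-\frac{1+\gamma}{j+1}\Big)^j-j\eta\ \ge\ 1-\frac{e^{-\gamma}}2-\frac{\gamma^2}4\ \ge\ \frac12+\frac\gamma4.$$
So any two of the sets $Q$ are joined by a popular pair.

**Colouring.** Use the pieces of $\mathcal D-P$ independently, as above. Whp every popular pair receives edges of both kinds. So $S$ roots a clique model in $G-P$ in which every two trees are joined by edges of both kinds. By (i), and using the matching edges, the same holds in $G-X_P$ for a set $S'$ containing all but $7\varepsilon t$ vertices of $N(X_P)$.

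Take a $k$-colouring $\varphi$ of $G-X_P$. Colour the trees so that all roots in $S'$ are $+$, and join trees whose roots have the same $\varphi$-colour by bichromatic edges. We get a small odd minor consisting of $G[X_P]$ and a clique, with one vertex for each colour on $S'$. Colour it with $k_0$ colours. At least $k_0$ colours are unused by $\varphi$ on $N(X_P)-S'$. Rename our colours to lie among these, agreeing with $\varphi$ on each class of $S'$ whose colour is among them. This extends $\varphi$ to $G$, a contradiction. ∎

For a set $Y$, let $F_Y$ be the graph on $Y\cup N(Y)$ formed by the edges with an end in $Y$. Let $t_*=1000t$.

**Lemma 12.** *There is a set $Y_*$ that is not small, such that $|N(Y_*)|\le16t+2$ and $F_{Y_*}$ has no bipartite $K_{2t_*}$ model.*

*Proof.* Suppose not. Call a non-empty set $Y$ a *region* if $|N(Y)|\le16t+2$. Then every region that is not small induces a bipartite $K_{t_*}$ model. This includes $V(G)$. Choose a minimal region $Y$ inducing such a model. Apply (T7) in $G$ to get a set $Z_1$ and a bipartite block $U$.

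Each component $P$ of $G-Z_1-V(U)$ has at most one neighbour in $U$. At most one component contains more than half of $N(Y)$. Let $Z$ consist of $Z_1\cup N(Y)$ and the neighbour in $U$ of that component, if any. For every other $P$ meeting $Y$, the set $P\cap Y$ is a smaller region, and so is small. By Lemmas 10 and 11, there are at most $2|Z|+L$ such components.

Delete $Z$ and their neighbours from $V(U)\cap Y$. This leaves a bipartite set $X_0$ with $|N(X_0)|\le100t$, containing at least $900t$ trees of the model. Among separations $(A,B)$ of $F_{X_0}$ with $N(X_0)\subseteq A$ and one of these trees in $B-A$, choose one of minimum order $s$. Put $S=A\cap B$ and $X=B-A$.

For $W\subseteq X$, let $\rho(W)$ be the least order of a separation $(A',B')$ of $G[X]$ with $W\subseteq A'$ and a tree in $B'-A'$, truncated at $s$. By submodularity, $\rho$ is a matroid rank function. By the minimality of $s$, we have $\rho(N(S')\cap X)\ge|S'|$ for all $S'\subseteq S$. So by Rado's theorem, the vertices of $S$ have distinct neighbours in $X$ forming a set of rank $s$. Split $S$ into $S_1,S_2$ according to the side of $X$ containing the chosen neighbour.

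Partition each $S_i$ into as few stable sets as possible. By (T8), the classes lie in disjoint trees through $X$, with even distances inside each class. The classes in $S_i$ are pairwise adjacent, so there are fewer than $t$ of them. Fold, delete the rest of $X$, and colour. Fewer than $2t$ colours appear on $S$, and two others suffice for $X$. This is a contradiction. ∎

From now on we work with subsets $Y$ of $Y_*$. Every minor of $F_Y$ has average degree $O(t\sqrt{\log t})$.

## 6 Separators

A separation $(A,B)$ of $F_Y$ *splits* $Y$ into $Y_1=Y-B$ and $Y_2=Y-A$, and
$$|N(Y_1)|+|N(Y_2)|\le|N(Y)|+2|A\cap B|.\tag{3}$$
The first lemma is a version for dense graphs of the method of Plotkin, Rao and Smith [28].

**Lemma 13.** *Fix $a\ge1$. If $Y\ne\emptyset$ and $|N(Y)|\le|Y|/2L^a$, then $Y$ contains a non-empty set $D$ with $|D|\le tL^{5a+15}$ and $|N(D)|\le|D|/L^a$.*

*Proof.* Let $g(n)=L^{-a}(\frac12+1/\log_2 4n)$. Choose a minimal non-empty $D\subseteq Y$ with $|N(D)|\le g(|D|)|D|$. Suppose $n=|D|>tL^{5a+15}$.

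By (3) and minimality, a separation of $F_D$ splitting $D$ into sets of sizes $n_1\le n_2$ has order at least $\phi n_1$, where $\phi=L^{-a}/(3\log_2^24n)$. Hence deleting a set $W$ with $|W|<\phi n/5$ leaves a component containing all but $2|W|/\phi$ vertices of $D$. By (T4), $n\le t^4$. Put $x=(n/t)^{1/5}\ge L^{a+3}$.

Given a set $U$ of at most $n/x$ vertices, repeatedly remove from $F_D-U$ a ball whose boundary is at most $1/2x$ times its size, together with that boundary. Radius $O(x\log n)$ suffices, and the boundaries have total size at most $n/x$. So some such ball $Q$ contains all but $O(nL^{a+1}/x)$ vertices of $D$.

Let $Z$ consist of $N(D)$ and the vertices of $D$ of degree greater than $tL$. Then $|Z|=o(n)$. By Lemma 10, $G[D]$ has a subgraph $H$ with $tn/4$ edges and maximum degree at most $tL$.

Choose $s=t\log t$ independent tuples, each of $\beta=\sqrt{n/t}$ uniformly random vertices of $D$. For each tuple in turn, let $U$ be the set of vertices used so far, and join the points of the tuple that lie in $Q$ by a tree inside $Q$. In total we use $O(s\beta x\log n)\le n/x$ vertices.

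The number of $H$-edges between two given tuples has mean $\frac12+o(1)$ and second moment at most $\frac34+o(1)$. So it is positive with probability at least $1/4$. Each tuple is independent of its ball $Q$ and of the other tuples. By the Chernoff bound, the expected maximum number of sampled points $H$-adjacent to one vertex is $O(s\beta tL/n+\log t)$. So the expected number of adjacencies lost because points of a given tuple miss $Q$ is
$$O\big(\beta\,(L^{a+1}/x)\,(s\beta tL/n+\log t)\big)=o(s).$$
Thus some minor of $F_D$ has average degree $\Omega(t\log t)$, a contradiction. ∎

**Lemma 14.** *There is $C_0=C_0(\varepsilon)$ such that the following holds for each fixed $a\ge1$. If $Y$ is small and $|Y|\ge L^{a+28}(t+|N(Y)|)$, then a separation of $F_Y$ of order at most $C_0t$ splits $Y$ into two sets of size at least $tL^a$.*

*Proof.* Let $c\le\varepsilon$ be a small constant, and let $m$ be a sufficiently large even constant. Put
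$$N=128\log^2m,\qquad q=\frac{ct}{N+1},\qquad q'=\frac{q}{1000(N+1)^4},\qquad C_0=5m,\qquad K=tL^a.$$
Suppose there is no such separation of $F=F_Y$. Partition $V(F)$ randomly into $R_0,\dots,R_N$, so that Lemma 4 holds for each part.

**Step 1: many hubs.** Apply Lemma 13 repeatedly with $a=2$, deleting each set found and its neighbours from $Y$. This can continue until a tenth of $Y$ is covered. So $Y$ contains $|Y|/(10tL^{25})$ disjoint sets $D$ with $|N(D)|\le|D|/L^2$.

Apply Lemma 10 to $D$ and $N(D)$ with $r=t/2$.

- In case (a), whp Lemma 8 gives a bipartite $K_q$ model in $D\cap R_0$.
- In case (b), $G[X]$ is not colourable from some lists of size $t/2$. Split the colours randomly into $N+1$ palettes. Then some $G[X\cap R_i]$ is not $t/(4N+4)$-choosable, and Lemma 9 gives a bipartite $K_q$ model in it.

After renumbering, $Y\cap R_0$ contains a family $\mathcal H$ of $\Omega(|Y|/tL^{25})$ disjoint bipartite $K_q$ models. Call them *hubs*. For each hub $H$, let $T_H$ consist of one *terminal* from each tree.

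**Step 2: well-connected hubs.** Call a separation $(A,B)$ of $F$ *light* if it has order at most $C_0t$ and $|Y-B|<K$. Every separation of order at most $C_0t$ is light one way round. The union $(A\cup A',B\cap B')$ and the intersection $(A\cap A',B\cup B')$ of light separations are light whenever their order is at most $C_0t$.

Let $\rho(T)$ be the least order of a light $(A,B)$ with $T\subseteq A$. Then $\rho(T)\le|T|$, and $\rho$ is submodular on sets of size at most $mq$. We claim that, given the set $T$ of terminals of fewer than $m$ hubs, some hub $H$ has $\rho(T\cup T_H)\ge\rho(T)+q/4$.

Suppose not. For each $H$, choose a light $(A_H,B_H)$ of order less than $\rho(T)+q/4$ with $T\cup T_H\subseteq A_H$. By submodularity, the union of any $4m$ of these has order at most $\rho(T)+mq\le2mq$. So one of the $4m$ separators has at most $q/2$ vertices outside the other sets $A_H$.

By averaging, there is a light $(A,B)$ such that $|(A_H\cap B_H)-A|\le q/2$ for at least $|\mathcal H|/4m$ hubs $H$. Put $Z=A\cap B$. For each of these hubs, $A_H-B_H-A$ has at most $q/2$ neighbours in $F-Z$. Hence $\Omega(t|\mathcal H|)$ vertices $v\in Y-\operatorname{Sat}(Z)$ lie in a set $P_v\subseteq V(F)-Z$ with $|P_v\cap Y|<K$ and at most $q/2$ neighbours in $F-Z$.

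Choose $P_v$ with as few such neighbours as possible, and then minimal. Write $N[P]$ for $P\cup N(P)$. In $F-Z$,
$$|N(P-N[P'])|+|N(P'-N[P])|\le|N(P)|+|N(P')|.$$
So $P_v$ and $P_{v'}$ are disjoint whenever $v\notin N[P_{v'}]$ and $v'\notin N[P_v]$. (This is the isolating cuts argument of [29].) Each $N[P_v]$ has at most $2K$ vertices in $Y$. We therefore find $\Omega(t|\mathcal H|/K)=\Omega(L^3(1+|N(Y)|/t))$ disjoint sets $P_v$.

Only $O(1+|N(Y)|/t)$ of them have more than $q/2$ vertices in $N(Y)\cup\operatorname{Sat}(Z)$. For all the others, $(P_v\cap Y)-\operatorname{Sat}(Z)$ is $Z$-pendant. This contradicts Lemma 11 and proves the claim.

Use the claim to choose $m$ hubs in turn. By submodularity, the terminals of any $j$ of them have $\rho\ge jq/4$.

**Step 3: linking across a bisection.** Divide each $T_H$ into sets $T_H^1,\dots,T_H^N$ of size $q/N$, and let $T^i=\bigcup_HT_H^i$. We claim that for any bisection of the $m$ hubs, $F[R_i\cup T^i]$ has disjoint paths across the bisection with exactly $q'$ ends in each $T_H^i$.

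If not, Menger's theorem gives some $j\ge1$ and a set of fewer than $jq'$ vertices that separates, in this graph, the sets $T_H^i$ of $j$ hubs from those of $j$ other hubs. By Lemmas 4 and 10, a set $U$ with $|U|\le jq/40N$ separates them in $F$.

On each side, at least $j/2$ of these hubs have a tree that avoids $U$ and has its terminal in $T_H^i$. For each such hub, all trees avoiding $U$ lie in one component of $F-U$. Add to $U$ the terminals of the trees it meets. We get a separation of order at most $jq/20$ with all terminals of $j/2$ hubs on each side. This contradicts Step 2.

**Step 4: building a model.** We choose $N$ bisections by the cut-matching strategy of Khandekar, Rao and Vazirani [10], using $R_i$ in round $i$. Let $M_i(b,b')$ be the number of paths of round $i$ between hubs $b$ and $b'$, divided by $q'$. Put $P_0=I$ and $P_i=\frac12(I+M_i)P_{i-1}$.

Let $p_b$ be the rows of $P_{i-1}$, let $u$ be the uniform vector, and let $\Phi=\sum_b\|p_b-u\|^2$. With positive probability, the inner products $x_b$ of $p_b-u$ with a standard Gaussian vector satisfy
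$$\sum_b x_b^2\ge\Phi/2\qquad\text{and}\qquad(x_b-x_{b'})^2\le8\log m\,\|p_b-p_{b'}\|^2\ \text{ for all }b,b'.$$
Bisect at the median of the $x_b$. Since $\sum x_b=0$, we have $\sum_{b,b'}M_i(b,b')(x_b-x_{b'})^2\ge2\sum x_b^2\ge\Phi$. By convexity, $\Phi$ decreases by at least $\frac14\sum M_i(b,b')\|p_b-p_{b'}\|^2\ge\Phi/(32\log m)$.

So all entries of $P_N$ are at least $1/2m$. A random walk with these transition matrices therefore ends outside any set of $j\le m/2$ hubs with probability at least $1/4$. It follows that at least $q'j/2$ paths leave each such set.

Swap colours on whole hubs so as to maximise the number of paths whose parity agrees with the colours of their ends. At least half the paths across every cut then agree. Retain only the agreeing paths and the trees at their ends. Their union, with the connecting edges of the hubs, is bipartite. View the paths as the edges of a multigraph on the hubs.

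Take $g=\lfloor\sqrt m\rfloor$ groups, and assign a hub to each pair of groups. By (T9), sending flow through all intermediate hubs, we can give each group a flow of value $\Omega(q'/\log m)$ that visits its $g-1$ hubs in turn. Since $m$ is constant, rounding down to edge-disjoint walks loses only $O(1)$ walks. Each walk gives a connected subgraph. These subgraphs are disjoint, and any two are adjacent in a common hub. So $F$ has a bipartite clique model of order $\Omega(t\sqrt m/\log^{11}m)\ge2t_*$, contrary to Lemma 12. ∎

**Lemma 15.** *Let $C_1=6C_0+1$. For each fixed $n$ there are non-empty small sets $Y_0\supseteq\dots\supseteq Y_n$ with $|N(Y_i)|\le C_1t$, such that every non-empty subset of $Y_{i+1}$ has more than $\varepsilon t$ neighbours in $Y_i$.*

*Proof.* Let $Y$ be small with $|Y|\ge L^{a+31}(t+|N(Y)|)$. Split it repeatedly, as in the conclusion of Lemma 14, until no part can be split. Say there are $p$ parts. By (3), their neighbourhoods have total size at most $|N(Y)|+2C_0tp$. No part satisfies the hypothesis of Lemma 14, so $p\ge2L^2(1+|N(Y)|/t)$. Hence at least $L^2$ parts have size at least $tL^a$ and at most $6C_0t$ neighbours.

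Apply Lemma 13 to $Y_*$ with a large exponent. The resulting set $D$ has $|N(D)|\ge\varepsilon t$, since otherwise a colouring of $G-D$ extends by Lemma 2. So the previous paragraph applies to $D$, and gives $Y_0$ of size at least $tL^{34n}$.

Given $Y_i$ of size at least $tL^{34(n-i)}$, put $Z=N(Y_i)$. Take $L^2$ parts of $Y_i$ as above, with $a=34(n-i-1)+1$, and delete $\operatorname{Sat}(Z)$ from each. All but $2C_1$ of them lose at most $t$ vertices. By Lemma 11, one of those contains no $Z$-pendant set. Take it as $Y_{i+1}$. ∎

## 7 Tubes: Proof of Theorem 1

A *tube* of length $n$ consists of the following.

- A small subgraph $T$ of $G$, with separations $(A_0,B_0),\dots,(A_n,B_n)$ such that $A_i\cap B_{i+1}=\emptyset$ and $B_0=A_n=V(T)$. The *cuts* $S_i=A_i\cap B_i$ have size at most a given $w$, and $T$ contains an $S_0$–$S_n$ path.
- A partition $I_1,I_2$ of the *interior* $I=V(T)-S_0-S_n$, and sets $Z_1,Z_2$ disjoint from $T$. Every edge of $G$ with an end in $I_j$ is in $T$ or has its other end in $Z_j$.

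We require the tube to be either *plain*, meaning $I_2=Z_2=\emptyset$, or *bipartite*, meaning $I_1$ and $I_2$ are stable. Its *cost* is $w+|Z_1|+|Z_2|$. It has *thickness* $\tau$ if every non-empty subset of $I$ has at least $\tau$ neighbours in $T$. The part between two cuts is a *subtube*. The *pair* of a subtube is formed by its interior and the edges of $T$ meeting that interior.

**There are plain tubes of any fixed length, with cost at most $3C_1t$ and thickness $0.9\varepsilon t$.** Take a long sequence from Lemma 15. By Ramsey's theorem, it has a subsequence $Y_{-1},Y_0,\dots,Y_n$ in which all the sizes $|N(Y_i)\cap N(Y_j)|$ differ by at most $\varepsilon t/(10n+10)$. A vertex in two of these neighbourhoods lies in all those between them. So the set $Z_1$ of such vertices has at most $\varepsilon t/10$ elements outside $N(Y_{-1})$.

Let $T$ be induced by $(Y_0\cup N(Y_0))-Y_n-Z_1$, with cuts $N(Y_i)-Z_1$. The property in Lemma 15 gives the thickness. Applied to a component of $G[Y_0-Z_1]$ meeting $Y_n$, it also gives the path.

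Put $\theta=\varepsilon/100$, $C_2=10C_1$ and $q=\theta\varepsilon t/10C_2$. A tube is *$\ell$-clean* if it has $w-\theta t$ disjoint $S_0$–$S_n$ paths, and every subtube of length at least $\ell$, with interior $I'$, satisfies:

(i) its pair is $q$-connected;

(ii) for $j=1,2$ and every set $Q$ of at most $q$ vertices, all but $2\theta t$ vertices of $Z_j$ have a neighbour in $(I'\cap I_j)-Q$.

**Lemma 16.** *Fix $\nu$ and $\ell_0\ge2$. Every sufficiently long tube of cost at most $C_2t$ and thickness $\tau\ge0.6\varepsilon t$ yields, for some $\ell\ge\ell_0$, an $\ell$-clean tube of the same kind. It has length $4\nu(\ell+6)$, no greater cost, and thickness $\tau-\varepsilon t/10$.*

*Proof.* Put $n_i=\ell_0$ for $i>C_2/\theta$, and $n_i=(n_{i+1}+1)(4\nu(n_{i+1}+6)+1)$ otherwise. Choose $i$ maximal such that some tube of this kind has length at least $n_i$, cost smaller by at least $i\theta t$, and thickness $\tau-iq$. Let $\ell=n_{i+1}$.

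Take $\ell+1$ disjoint subtubes of length $4\nu(\ell+6)$. If each has a cut of size less than $w-\theta t$ between its ends, these cuts contradict the maximality of $i$. So one of them has $w-\theta t$ disjoint paths between its ends. We show that it is $\ell$-clean. By thickness $2w\ge\varepsilon t/2$, so there are at least $\varepsilon t/5$ paths.

If (ii) fails, move $Q$ from the subtube to the sets $Z_j$, and discard the $2\theta t$ vertices with no neighbour. This contradicts maximality.

If (i) fails, then fewer than $q$ vertices separate the pair into sides $A$ and $B$, both meeting the interior. By thickness, each side contains at least $\varepsilon t/2-q$ vertices of the two end cuts. Our paths contain $w-\theta t$ disjoint subpaths across this subtube, whose ends cover all but $2\theta t$ vertices of the end cuts. So each side contains at least $2\theta t$ of these subpaths entirely. Hence $B$ gives a tube with cuts of size at most $w-2\theta t$. Adding the separator to the sets $Z_j$, we again contradict maximality. ∎

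Let $\nu$ be a large constant, chosen below. Apply Lemma 16 to a plain tube. Suppose the pair of some subtube of length at least $\ell$ is not $q$-rich. Deleting fewer than $q$ vertices then gives a bipartite tube, and we apply Lemma 16 to that. (We take $\ell_0$ in the first application large enough to allow this.) So we have an $\ell$-clean tube that is either bipartite, or plain with all such pairs $q$-rich.

Let its length be $4a$, and let $Z=Z_1\cup Z_2$. The cuts $S_a,S_{2a},S_{3a}$ divide it into two *inner* and two *outer* stretches. In each stretch, choose $\nu$ disjoint subtubes of length $\ell+4$ avoiding the ends of the stretch. Call them *zones*. Let $X$ be the interior between $S_a$ and $S_{3a}$. We shall colour $G-X$ and extend the colouring to $X$.

**Lanes.** Take $w-\theta t$ disjoint paths through the tube. Discard those with more than $t^{0.1}$ vertices, and those meeting one of $S_a,S_{2a},S_{3a}$ twice. Put each remaining path into each of $R_0,R_1,R_2$ with probability $\theta/3C_2$, these events being exclusive. Put each vertex on none of the remaining paths into a random $R_i$. Call the unassigned paths *lanes*.

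Whp Lemma 6 holds in every zone, for all sets of at most $6r$ terminals, where $r=\Omega(t)$ and $r\le q/2$. Whp the sets $S^-\subseteq S_a$ and $S^+\subseteq S_{3a}$ of lane vertices each omit at most $7\theta t$ vertices of their cut. Choose $\nu\ge C_2t/r+20/\varepsilon$.

Give each vertex of $S^-\cup Z\cup S^+$ a *side*. In the plain case all sides are equal. In the bipartite case, a vertex of $I_j$ has side $j$, and for each $z\in Z$ we fix one $j$ with $z\in Z_j$ and give $z$ side $3-j$.

**Joining pairs.** Consider a stretch with $S^-$ as an end. Let $M$ be a union of disjoint paths on the vertex set $S^-\cup Z$, each edge joining vertices of the same side. We claim that for some $M'\subseteq M$, omitting at most $10\theta t$ edges, the components of $M'$ lie in disjoint trees through the stretch and $Z$. Moreover, distances within each component are even.

Follow each lane from its vertex in $S^-$, and treat the zones in order. While more than $10\theta t$ edges of $M$ remain, they contain a matching of size $5\theta t$. Let the current zone lie between cuts $S_c$ and $S_d$, numbered away from $S^-$.

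By (ii), we can greedily choose $r$ edges of the matching and give each end $z\in Z$ a neighbour $y_z$ strictly between $S_{c+2}$ and $S_{d-2}$, in the appropriate $I_j$. These neighbours are distinct for distinct edges. Represent such an end by $y_z$. Represent an end in $S^-$ by the first vertex of its lane in $S_{c+1}$.

If some $y_z$ lies on a lane, delete the part of that lane strictly between its first vertex in $S_{c+2}$ and its last vertex in $S_{d-2}$. Now use Lemma 6 to join the representatives of each chosen edge, and to rejoin the broken lanes. We prescribe the parities in the plain case, and they are automatically correct in the bipartite case. Each zone handles $r$ edges, so the claim follows. The same holds for $S^+$.

**Colouring $G-X$.** Partition $S^-\cup Z\cup S^+$ into as few classes as possible, subject to the following. Each class is stable, has only one side, and meets $Z$ if it meets both $S^-$ and $S^+$. By minimality, two classes of the same side that meet $S^-\cup Z$ are adjacent. The same holds for $S^+\cup Z$.

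Arrange each class along a path, with its vertices from $S^-$ first, then $Z$, then $S^+$. Apply the claim in the two inner stretches (omitting $S_{2a}$), fold, and delete the rest of $X$. Colouring the result gives a $k$-colouring $\varphi$ of $G-X$ that is constant on all but $20\theta t$ classes. The exceptional classes use at most $40\theta t$ colours. This use of contraction goes back to Dirac and Mader; see [2] for background.

Apply the claim also in the two outer stretches. All but $20\theta t$ classes then lie in disjoint trees outside $X$, with even distances. Call a class *good* if it is exceptional in neither step. At most $74\theta t\le\varepsilon t$ colours appear on $N(X)$ outside the good classes.

**The bipartite case.** The good classes of one side that meet $S^-\cup Z$ form an odd clique model. So at most $2t+\varepsilon t$ colours appear on $N(X)\cap(S_a\cup Z)$, and likewise on $N(X)\cap(S_{3a}\cup Z)$. Colour the neighbours of $S_{3a}$ in $X$ with two colours absent from the second set. Colour the rest of $X$ with two further colours absent from the first. This extends $\varphi$, a contradiction.

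**The plain case.** Fold the good classes using the outer trees, and keep only them and $X$. This small odd minor has a $k_0$-colouring $\psi$. Let $\Gamma$ be the set of colours not used by $\varphi$ on $N(X)$ outside the good classes, so $|\Gamma|\ge k_0+\varepsilon t$.

The good classes meeting $S^-\cup Z$ are pairwise adjacent. So there is an injection $\pi^-:[k_0]\to\Gamma$ taking $\psi(Q)$ to $\varphi(Q)$ for each such class $Q$ with $\varphi(Q)\in\Gamma$. Define $\pi^+$ similarly for $S^+\cup Z$.

There are injections $\pi^-=\pi_0,\pi_1,\dots,\pi_s=\pi^+$, with $s\le20/\varepsilon$, in which each step moves values only to colours unused by the previous injection. Indeed, two steps correct any $\varepsilon t/2$ wrong values: first vacate their targets, then move them there. Values on which $\pi^-$ and $\pi^+$ agree are never moved.

For $x\in X$, let $i(x)$ be the distance in $G[X]$ from $x$ to the neighbours of $S_a$, truncated at $s$. Colour $x$ with $\pi_{i(x)}(\psi(x))$.

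- Adjacent vertices of $X$ get different colours, since their values of $i$ differ by at most one.
- Neighbours of $S_a$ use $\pi^-$.
- Neighbours of $S_{3a}$ use $\pi^+$, since more than $s$ disjoint cuts lie between $S_a$ and $S_{3a}$.
- For a good class $Q$ meeting $Z$ with $\varphi(Q)\in\Gamma$, every $\pi_i$ takes $\psi(Q)$ to $\varphi(Q)$.

So $\varphi$ extends to a $k$-colouring of $G$. This final contradiction proves Theorem 1. ∎
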